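\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\veps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Blowup for NLS on Domains and Tori]{Blowup for Nonlinear Schr\"odinger Equation on Arbitrary Bounded Domains and on Tori}
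\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing NLS in a bounded container. The virial criterion of Glassey and Kavian, by which negative energy forces blowup, needs a star-shaped container.
We remove this geometric condition in the mass-critical case. On every smooth bounded domain and on every flat torus, each solution whose energy lies below a level determined by its mass blows up in finite time. No symmetry, localization or smallness is assumed, and the level must depend on the mass.
For $1+4/n<p<1+4/(n-1)$ we prove the same on every compact Riemannian manifold, with rotation allowed and with the optimal power of the mass.
The mass-critical proof rests on a virial inequality for a variance taken about moving clusters, and on a Strichartz estimate in which the boundary flux is a source term.
\end{abstract}

\maketitle
\tableofcontents

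\section{Introduction}\label{s:intro}
The initial-boundary value problem for the focusing nonlinear Schr\"odinger equation (NLS) in a container $D$ of dimension $n\ge2$ takes the form
\begin{align}\label{e:nls}
&iu_t=-\frac12\Delta u+V(x)u-|u|^{p-1}u,\\
&u|_{\Sigma}=0,\qquad u(0)=u_0,\notag
\end{align}
where $\Sigma=\pa D$ and $V\in C^1(\overline D)$ is real. Here $D$ is either a bounded domain in $\R^n$ with smooth boundary, or a flat torus $\R^n/\Gamma$, in which case $\Sigma=\emptyset$. The flow conserves the mass and the energy,
\[
M(u)=\int|u|^2,\qquad E(u)=\int\Big(\frac12|\nabla u|^2+V|u|^2-\frac{2}{p+1}|u|^{p+1}\Big).
\]
For $n=2$ and $p=3$ the equation describes an attractive Bose--Einstein condensate in a box or ring trap, and the self-focusing of a beam in a hollow fiber \cite{FM}.

On $\R^n$, a solution with negative energy and finite variance $J(t)=\int|x|^2|u|^2$ blows up whenever $p\ge1+4/n$ \cite{Gl}. On a domain, $J''$ contains the extra term $-\int_\Sigma x\cdot\nu\,|\pa_\nu u|^2$, where $\nu$ is the outer normal. Kavian \cite{Ka} observed in 1987 that the argument survives if $D$ is star-shaped. On a general domain this term has no sign, and on a torus the variance is not defined. This leaves the question of whether the conserved quantities alone can force blowup in these geometries.

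Our first theorem answers it at the mass-critical power. Solutions are understood in the $H^2$ class, see Definition \ref{d:sol}.

\begin{theorem}[mass-critical blowup criterion]\label{t:crit}
Let $p=1+\frac4n$, and let $D$ be any smooth bounded domain in $\R^n$ or any flat torus. For every $M>0$ there is $E_*=E_*(M,D,V)>0$ with the following property. If $u$ is a solution of \eqref{e:nls} on an interval $I$ and
\begin{equation}\label{e:hyp}
M(u)\le M,\qquad E(u)<-E_*,
\end{equation}
then $|I|\le (E_*/|E(u)|)^{1/2}$.
\end{theorem}

For the planar cubic equation the conclusion extends to the energy space.

\begin{corollary}\label{c:2d}
Let $n=2$ and $p=3$. If $u_0\in H^1_0(D)$ satisfies \eqref{e:hyp}, then the maximal solution has a bounded lifespan, and $\|\nabla u(t)\|_2\to\infty$ at both of its ends.
\end{corollary}

Data satisfying \eqref{e:hyp} exist at every mass above $\|Q\|_2^2$, where $Q$ is the ground state on $\R^n$, because the energy is unbounded below at such a mass \cite{We}. For example, take any $f\in H^2\cap H_0^1(D)$, any $x_0\in D$, and any $\varphi\in C_c^\infty(\R^n)$ whose energy with $V=0$ is negative. Then $f+k^{n/2}\varphi(k(\cdot-x_0))$ satisfies \eqref{e:hyp}, with a fixed $M$, for all large $k$.

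Let us compare this with earlier work. Besides star-shaped domains, Kavian \cite{Ka} treated certain other domains for larger powers and gave examples with periodic or Neumann conditions. Ogawa and Tsutsumi \cite{OT} obtained a criterion on the circle under a localization hypothesis on the data. Ma and Zhao \cite{MZ} treated symmetric data on the sphere. On general domains, blowup solutions with mass equal or close to $\|Q\|_2^2$ were constructed perturbatively by Burq, G\'erard and Tzvetkov \cite{BGT03} and by Planchon and Rapha\"el \cite{PR}, see also \cite{Ba}. Very recently, Yang \cite{Ya} and Liu and Yang \cite{LY} removed the finite variance hypothesis on $\R^n$ for $1+\frac4n<p\le1+\frac4{n-1}$, using a multiplier that depends monotonically on the mass distribution. Their method loses a small multiple of $\|\nabla u\|_2^2$, which cannot be afforded at $p=1+4/n$. To our knowledge, no criterion in terms of mass and energy alone was known on a general domain or on a torus.

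Our argument resembles the approach of Basharat, Hajaiej, Hu and Zheng \cite[Sections 4 and 6]{BHHZ} to the rotational NLS on $\R^n$. At $p=1+4/n$ they use the conservation laws to turn the virial identity into a forced second order equation for $J(t)$. The forcing depends on $u$ and is never computed; only its integral against a nonnegative kernel matters. Our argument differs in two main ways.

First, we replace $J$ by a \emph{clustered variance} $J_h$. It measures the distance from each particle to the center of its own cluster, at a resolution $h$. The centers are pushed slightly into $D$, and this gives the boundary term the good sign on any smooth domain. The clusters are selected by the sum-of-norms functional from statistics \cite{HJBV,LOL}, and $J_h$ is its Moreau envelope \cite{Mo}. The idea of letting the multiplier depend monotonically on the density is due to Yang \cite{Ya}.

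Second, the forcing now has the wrong sign. It is the potential energy outside the clusters. We bound its time integral, by Strichartz estimates, in terms of quantities that the virial inequality controls at a finer resolution. One of these is the boundary flux. This lets us use the Strichartz estimates of $\R^n$, which lose no derivatives. The bound is sublinear, so an iteration over all resolutions closes.

The second part of the paper concerns supercritical powers. Here we allow curvature and rotation, and consider
\begin{equation}\label{e:rnls}
iu_t=-\frac12(\nabla-iA)^2u+Vu-|u|^{p-1}u,\qquad u|_\Sigma=0,
\end{equation}
on a smooth compact Riemannian manifold $(\overline D,g)$ whose boundary $\Sigma$ may be empty. The real one-form $A$ is smooth, and $\nabla$ is replaced by $\nabla_A=\nabla-iA$ in the energy. A container rotating with frequency $\Omega$ corresponds to $A=\Omega(-x_2,x_1,0,\dots,0)$, with $-|A|^2/2$ included in $V$. For $p<1+\frac4{n-1}$ put
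\[
\gamma=1+\frac{2(p-1)}{4-(n-1)(p-1)}.
\]

\begin{theorem}\label{t:super}
Let $1+\frac4n<p\le1+\frac4{n-1}$. There are $C_*,M_*>0$, depending only on $p,D,g,A,V$, such that the following holds. Let $u\neq0$ solve \eqref{e:rnls} on an interval $I$, with mass $M$ and energy $E$. Suppose that either
\begin{enumerate}
\item[(a)] $p<1+\frac4{n-1}$ and $E\le-C_*(M+M^\gamma)$, or
\item[(b)] $p=1+\frac4{n-1}$, $M\le M_*$ and $E\le-C_*M$.
\end{enumerate}
Then $|I|\le C_*(M/|E|)^{1/2}$.
\end{theorem}

Part (b) includes the cubic equation in three dimensions. The proof, in Section \ref{s:super}, localizes the multiplier of \cite{Ya,LY} to charts. As in \cite{BHHZ}, the rotation is handled by the diamagnetic inequality.

Finally, Section \ref{s:standing} shows that the form of these criteria is necessary. On an annulus and on a torus there are standing waves with $E\le-cM^\gamma$ for every large $M$. So negative energy alone does not suffice, $E_*$ must grow with $M$, and the exponent $\gamma$ in Theorem \ref{t:super} cannot be lowered.

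\section{Preliminaries}\label{s:prelim}

\subsection{Wellposedness}
\begin{definition}\label{d:sol}
A solution on $I$ is a function
\[
u\in C(I,H^2\cap H_0^1(D))\cap C^1(I,L^2(D))
\]
that satisfies the equation in $L^2$. If $\Sigma=\emptyset$, then $H^1_0=H^1$.
\end{definition}

For our powers $H^2\subset L^{2p}$, and solutions conserve mass and energy. If $n\le3$, then $H^2\subset L^\infty$. In that case every $u_0\in H^2\cap H_0^1$ has a unique maximal solution, whose $H^2$ norm diverges at a finite end of the lifespan. The proofs of the two theorems use no local theory. For Corollary \ref{c:2d} we need the following facts, see \cite[Section 3.6]{Ca}, \cite{BG} and \cite{BGT04}.

\begin{proposition}\label{p:lwp}
Let $n=2$, $p=3$ and $u_0\in H_0^1(D)$. Then \eqref{e:nls} has a unique maximal solution in $C(I,H^1_0)$. It conserves mass and energy, and $\|\nabla u(t)\|_2\to\infty$ at any finite end of $I$. For each compact $I'\subset I$, the solutions with data close enough to $u_0$ in $H_0^1$ exist on $I'$. If $u_0\in H^2$, then $u$ is a solution on $I$ in the sense of Definition \ref{d:sol}.
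\end{proposition}

When dealing with \eqref{e:nls} we always regard $D$ as an open subset of a flat torus $\T=\R^n/\Gamma$, taking a large torus if $D\subset\R^n$. We extend $u$ by zero, and identify functions on $\T$ with periodic functions on $\R^n$. Then $u\in C(I,H^1(\T))$, and in the sense of distributions on $\T$,
\begin{equation}\label{e:ext}
iu_t+\frac12\Delta u=Vu-|u|^{p-1}u-\frac12\,\pa_\nu u\,dS,
\end{equation}
where $dS$ is the surface measure on $\Sigma$.

\subsection{Strichartz estimates for $e^{it\Delta/2}$}
Throughout, $q=2+4/n$ and $q'=q/(q-1)$. If $w\in C(I,L^2(\R^n))$ solves $iw_t+\frac12\Delta w=f_1+f_2$ and $t_0\in I$, then \cite[Section 2.3]{Ca}
\begin{equation}\label{e:str}
\|w\|_{L^q(I\times\R^n)}\le C_n\big(\|w(t_0)\|_2+\|f_1\|_{L^{q'}(I\times\R^n)}+\|f_2\|_{L^1(I,L^2)}\big).
\end{equation}
We also use local smoothing \cite{CS}: for $\chi\in C_c^\infty(\R^n)$,
\begin{equation}\label{e:ls}
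\|\chi e^{it\Delta/2}f\|_{L^2([0,1]\times\R^n)}\le C_\chi\|f\|_{H^{-1/2}}.
\end{equation}

\section{Virial identity on a domain}\label{s:virial}

\subsection{Virial identity for \eqref{e:rnls}}
Write
\[
\rho=|u|^2,\qquad j=\Im(\bar u\nabla_Au),\qquad \cS=\Re\big(\nabla_Au\otimes\overline{\nabla_Au}\big).
\]
Then $\pa_t\rho+\dive j=0$. The following identity is classical, cf. \cite{Ka}. It contains the case of \eqref{e:nls}, where $A=0$.

\begin{lemma}[Virial identity]\label{l:virial}
Let $u$ solve \eqref{e:rnls}, and let $X$ be a Lipschitz vector field that does not depend on $t$. Then
\begin{align}
\frac{d}{dt}\int X\cdot j={}&\int\Big(\nabla X:\cS-\frac14\dive X\,\Delta\rho-\frac{p-1}{p+1}\dive X\,|u|^{p+1}\Big)\label{e:virial}\\
&+\int\big(dA(X,j)-\rho\,X\cdot\nabla V\big)-\frac12\int_\Sigma X\cdot\nu\,|\pa_\nu u|^2.\notag
\end{align}
\end{lemma}

\begin{proof}
Since $u\in C(I,H_0^1)\cap C^1(I,L^2)$, the left side equals
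\[
\Re\int\overline{\Big(-\frac12\nabla_A^2u+Vu-|u|^{p-1}u\Big)}\,\big(2X\cdot\nabla_Au+u\dive X\big).
\]
On $\Sigma$ we have $\nabla_Au=\nu\,\pa_\nu u$. One integration by parts, and the commutation of two magnetic derivatives, give
\begin{align*}
-\Re\int\overline{\nabla_A^2u}\;X\cdot\nabla_Au={}&\int\Big(\nabla X:\cS-\frac12\dive X|\nabla_Au|^2+dA(X,j)\Big)\\
&-\frac12\int_\Sigma X\cdot\nu|\pa_\nu u|^2.
\end{align*}
Next, $-\frac12\Re(\bar u\nabla_A^2u)=-\frac14\Delta\rho+\frac12|\nabla_Au|^2$. The remaining terms equal $\int(V-|u|^{p-1})\dive(\rho X)$, which we integrate by parts.
\end{proof}

Note that $\rho\in C(I,W^{2,1})$ and that $\rho$ and $\nabla\rho$ vanish on $\Sigma$. So derivatives can be moved from $\rho$ to $\dive X$ without boundary terms.

\subsection{Strichartz estimate with a source on the boundary}
As a first application we estimate the last term of \eqref{e:ext}. Let $\Sigma_0$ be a compact subset of the lift of $\Sigma$ to $\R^n$. The trace bound \eqref{e:trace} below is a weak relative of the restriction estimates in \cite{BGT07}. Any positive power of $\tau$ would serve our purpose.

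\begin{lemma}\label{l:source}
Let $I=[t_0,t_0+\tau]$ with $\tau\le1$. For $G\in L^2(I\times\Sigma_0)$,
\[
\Big\|\int_{t_0}^te^{i(t-s)\Delta/2}\big(G(s)\,dS\big)\,ds\Big\|_{L^q(I\times\R^n)}\le C\tau^{1/8}\|G\|_{L^2(I\times\Sigma_0)}.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{e:trace}
\|e^{it\Delta/2}f\|_{L^2([0,\tau]\times\Sigma_0)}\le C\tau^{1/8}\|f\|_2.
\end{equation}
Let $\|f\|_2=1$. Decompose $f=\sum f_N$ over dyadic frequencies $N\ge1$, and put $w=e^{it\Delta/2}f_N$. Let $r$ be a smooth function on $\R^n$ that equals the signed distance to the lifted boundary near that boundary. Let $0\le\chi\in C_c^\infty$ equal $1$ near $\Sigma_0$. By \eqref{e:ls},
\begin{equation}\label{e:lsN}
\int_0^1\int_{\operatorname{supp}\chi}\big(N^2|w|^2+|\nabla w|^2\big)\le CN.
\end{equation}
Let $\delta=\delta_0N^{-2/3}$, with $\delta_0$ small and fixed, and let $X=\chi\arctan(r/\delta)\nabla r$. Then
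\[
\nabla X=\frac{\chi\,\nabla r\otimes\nabla r}{\delta(1+r^2/\delta^2)}+O(1),\qquad \Delta\dive X=O(\delta^{-3}).
\]
Integrate \eqref{e:virial}, for the free equation on $\R^n$, over $[0,1]$. Since $|\int X\cdot j|\le CN$, we get from \eqref{e:lsN}
\[
\frac1\delta\int_0^1\int_{|r|<\delta}\chi|\nabla r\cdot\nabla w|^2\le C(N+\delta^{-3}N^{-1})\le CN.
\]
The fundamental theorem of calculus on normal segments of length $\delta$ now gives
\begin{align*}
\int_0^1\int_{\Sigma_0}|w|^2&\le C\int_0^1\int_{|r|<\delta}\chi\big(\delta^{-1}|w|^2+\delta|\nabla r\cdot\nabla w|^2\big)\\
&\le C(\delta^{-1}N^{-1}+\delta^2N)\le CN^{-1/3}.
\end{align*}
Also $\int_{\Sigma_0}|w|^2\le C\|w\|_2\|w\|_{H^1}\le CN$ at each time. So the left side of \eqref{e:trace} is at most $C\sum_N\min(\tau N,N^{-1/3})^{1/2}\le C\tau^{1/8}$.

The dual of \eqref{e:trace}, composed with \eqref{e:str}, gives the asserted bound with $\int_{t_0}^t$ replaced by $\int_I$. By the Christ--Kiselev lemma \cite{CK}, an $L^2_t\to L^q_t$ bound with $q>2$ persists, up to a constant factor, when the kernel is restricted to $s<t$. We apply it after mollifying in $x$, and then remove the mollifier.
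\end{proof}

\section{Virial inequality for the clustered variance}\label{s:cluster}
In this section and the next, $p=1+4/n$, and $u$ solves \eqref{e:nls} on $I$ with $M(u)\le M$. We may assume $M\ge1$. Constants may depend on $D,\T,V,M$, but not on $u$, $t$ or $h$. We fix a small $\veps=\veps(n)\in(0,\frac12)$, whose value is given by Lemma \ref{l:local}. We write $\rho_t(U)=\int_U|u(t)|^2$, and $U^d$ for the $d$-neighborhood of $U\subset\T$.

\subsection{The clustered variance}
Let $k_1,\dots,k_n$ be a basis of the lattice dual to $\Gamma$. Let $\iota(x)=c\,(e^{2\pi ik_l\cdot x})_{l=1}^n$, with $c>0$ so small that $\iota$ is $1$-Lipschitz. Define the even periodic function $W$ by
\[
W(x-y)=|\iota(x)-\iota(y)|.
\]
It has the following properties.
\begin{enumerate}
\item[(W1)] $W$ is $1$-Lipschitz, $W\ge c_0\dist(\cdot,\Gamma)$ for some $c_0\in(0,1]$, and $|\nabla^2W|\le C/\dist(\cdot,\Gamma)$ off $\Gamma$.
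\item[(W2)] $W+C|x|^2$ is convex, because $W$ is a supremum of functions with uniformly bounded Hessians.
\item[(W3)] $\iint W(x-y)\,d\omega\,d\omega\le0$ for every finite signed measure $\omega$ of total mass zero, because the Euclidean distance is of negative type.
\end{enumerate}
Fix $b\in C^\infty(\T)$ with $\nabla b=\nu$ on $\Sigma$; if $\Sigma=\emptyset$, take $b=0$. Let $\eta\ge0$ be a smooth even function supported in the unit ball, with $\int\eta=1$, and let $\eta_h=h^{-n}\eta(\cdot/h)$. Two constants, $\kappa\in(0,\frac12)$ small and $R$ large, will be fixed in Lemma \ref{l:X}. For $0<h\le h_0$, with $h_0$ small, put
\[
\lambda=\frac{4h}{c_0\veps},\qquad L=2M\lambda,\qquad d=RL.
\]
These are fixed multiples of $h$, and $L\ge h$.

Define a smooth positive density and a velocity on $\T$ by
\[
\sigma=\eta_h*\rho+\frac{\kappa\veps}{|\T|},\qquad j_h=\eta_h*j,\qquad v=\frac{j_h}{\sigma}.
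\]
Then $\int\sigma\le2M$ and $\pa_t\sigma+\dive(\sigma v)=0$. By Lemma \ref{l:virial}, $j_h$ and $v$ are $C^1$ in $t$ with values in $C^k(\T)$, for every $k$.

Fix $t_*\in I$. For $a$ in a fundamental cell of $\Gamma$, let $\Psi(t,a)\in\R^n$ solve $\dot\Psi=v(t,\Psi)$ with $\Psi(t_*,a)=a$. Put $d\mu=\sigma(t_*,a)\,da$. Modulo $\Gamma$, the map $\Psi(t)$ sends $\mu$ to $\sigma(t)\,dx$. We view $\Psi$ as a $C^2$ curve in the Hilbert space $L^2(\mu;\R^n)$, whose norm and inner product are written $\|\cdot\|$ and $\la\cdot,\cdot\ra$.

\begin{definition}
The clustered variance at resolution $h$ is
\begin{equation}\label{e:Jh}
J_h(t)=\min_{Y\in L^2(\mu;\R^n)}\Big\{\frac12\|\Psi(t)-Y\|^2+\mathcal W(Y)\Big\},
\end{equation}
where
\[
\mathcal W(Y)=\frac\lambda2\iint W\big(Y(a)-Y(a')\big)\,d\mu\,d\mu+3L\int b(Y)\,d\mu.
\]
\end{definition}

The functional $\mathcal W$ is bounded and Lipschitz. By (W2), $\mathcal W+\frac14\|\cdot\|^2$ is convex if $h_0$ is small. Hence $|J_h|\le C$, and there is a unique minimizer $Y(t)$. The functional in \eqref{e:Jh} exceeds its minimum by at least $\frac14\|Y-Y(t)\|^2$. Adding this inequality at two times gives
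\begin{equation}\label{e:coco}
\la\Psi(t)-\Psi(s),Y(t)-Y(s)\ra\ge\frac12\|Y(t)-Y(s)\|^2.
\end{equation}
So $Y$ is a locally Lipschitz curve, and is differentiable for a.e. $t$.

\subsection{The multiplier}
Fix $t$ and set
\[
\Phi(y)=\lambda\int W\big(y-Y(t,a)\big)\,d\mu+3Lb(y).
\]
For small $h_0$, the function $\Phi+\frac14|y|^2$ is convex. This remains true if the integral is restricted to a subset. Let $T(x)$ be the unique minimizer in
\[
\phi(x)=\min_{y\in\R^n}\Big\{\frac12|x-y|^2+\Phi(y)\Big\}.
\]
As in \eqref{e:coco}, $(x-x')\cdot(T(x)-T(x'))\ge\frac12|T(x)-T(x')|^2$. Thus $T$ is $2$-Lipschitz, and $\nabla T\ge0$ as a quadratic form. The function $\phi$ is periodic, and its gradient is
\[
\xi(x):=x-T(x).
\]
Suppose $\Phi=\Phi_1+\Phi_2$, with $\Phi_1$ differentiable at $T(x)$. Then minimality gives
\begin{equation}\label{e:EL}
|\xi(x)-\nabla\Phi_1(T(x))|\le\operatorname{Lip}\Phi_2.
\end{equation}
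Taking $\Phi_1=3Lb$, we find
\begin{equation}\label{e:xi}
|\xi-3L\nabla b\circ T|\le L,\qquad |\xi|\le C_1L,\qquad C_1=1+3\|\nabla b\|_\infty.
\end{equation}

We claim that $Y(t)=T\circ\Psi(t)$ a.e. Otherwise there are $c>0$ and a set of positive measure on which replacing $Y$ by $T\circ\Psi$ lowers $\frac12|\Psi-Y|^2+\Phi(Y)$ by at least $c$. Make this replacement on a subset of small measure $s$. Since $W$ is bounded, the functional in \eqref{e:Jh} changes by at most $-cs+Cs^2<0$, a contradiction.

Our multiplier is
\[
X=\eta_h*\xi,\qquad\text{and we put}\qquad\Pi=\Id-\nabla X=\eta_h*\nabla T.
\]
Define two sets where the mass is thinly spread:
\[
G_h(t)=\{x:\rho_t(B(x,h))<\veps\},\qquad N_h(t)=\{x:\rho_t(B(x,d))\le3\kappa\veps\}.
\]

\begin{lemma}\label{l:X}
One can fix $\kappa$, then $R$, and then $h_0$, so that the following hold for $h\le h_0$.
\begin{enumerate}
\item[(a)] $\Pi\ge0$, $|X|+|\Pi|\le C$ and $|\Delta\dive X|\le Ch^{-2}$. Moreover, $X\cdot\nu\ge L$ on $\Sigma$.
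\item[(b)] $\Pi=0$ outside $G_h(t)$.
\item[(c)] $\Pi\ge\frac12\Id$ on $N_h(t)$.
\item[(d)] If $\|Y(t)-Y(s)\|\le L\sqrt{\kappa\veps}$, then $\rho_t(U)\le\rho_s(U^d)+2\kappa\veps$ for every open $U\subset\T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first assertions follow from the properties of $T$ and from \eqref{e:xi}. On $\Sigma$, \eqref{e:xi} gives $X\cdot\nu\ge3L-L-CL(h+C_1L)\ge L$.

(b) Let $x_0\notin G_h(t)$ and $B=B(x_0,2h)$, so that $\int_B\sigma\ge\veps$. Let $\overline T$ be the mean of $T$ on $B$ with respect to $\sigma$, and put $e=T-\overline T$. Replace $T$ by $\overline T$ on $B$, and correspondingly on the lattice translates of $B$. Composing with $\Psi(t)$ gives a competitor in \eqref{e:Jh}. We estimate the change in three parts.

Since $\int_Be\,\sigma=0$, the quadratic term changes by
\[
\int_B\Big((x-x_0)\cdot e-\frac12|e|^2\Big)\sigma\le2h\int_B|e|\sigma-\frac12\int_B|e|^2\sigma.
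\]
The interaction of $B$ with its complement, together with the term containing $b$, has the form $\int_B\Phi_B(T)\sigma$, where $\Phi_B+\frac14|y|^2$ is convex. By Jensen's inequality it increases by at most $\frac14\int_B|e|^2\sigma$. The interaction of $B$ with itself drops to zero. Since $T(B)$ has diameter at most $8h$, (W1) shows that it was at least
\[
\frac{\lambda c_0}2\int_B\int_B|e(x)-e(x')|\,\sigma\sigma\ge\frac{\lambda c_0\veps}{2}\int_B|e|\sigma=2h\int_B|e|\sigma.
\]
The total change is therefore at most $-\frac14\int_B|e|^2\sigma$. By minimality $e=0$. So $T$ is constant on $B$, and $\Pi(x_0)=0$.

(c) Let $x\in N_h(t)$, and take $R\ge8(C_1+1)$. Put
\[
\Phi_2(y)=\lambda\int_{B(x,d/2)}W(y-T(x'))\,\sigma(x')\,dx',\qquad\Phi_1=\Phi-\Phi_2.
\]
The $\sigma$-mass of $B(x,d/2)$ is at most $4\kappa\veps$. Hence $\operatorname{Lip}\Phi_2\le16\kappa h/c_0$. If $x'\notin B(x,d/2)$, then $T(x')$ is at distance at least $3d/8$ from $x$ in $\T$. By (W1), on $B(x,d/4)$ we have
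\[
|\nabla^2\Phi_1|\le CL/d+CL\le\kappa,
\]
if $R$ is large and $h_0$ is small. This ball contains $T(B(x,h))$. So \eqref{e:EL} gives $|\xi(y)-\xi(x)|\le34\kappa h/c_0$ for $y\in B(x,h)$. Therefore $|\nabla X(x)|\le34\kappa c_0^{-1}\|\nabla\eta\|_1$. We fix $\kappa$ so that this is at most $\frac12$.

(d) By Chebyshev's inequality, $|Y(t)-Y(s)|\le L$ outside a set of $\mu$-measure at most $\kappa\veps$. Where this holds, $|\Psi(t)-\Psi(s)|\le(2C_1+1)L\le d-2h$. Hence
\[
\rho_t(U)\le\int_{U^h}\sigma(t)\le\int_{U^{d-h}}\sigma(s)+\kappa\veps\le\rho_s(U^d)+2\kappa\veps.\qedhere
\]
\end{proof}

\subsection{The virial inequality}
Define
\[
\cD_h(t)=\|\dot Y(t)\|^2+\int_{N_h(t)}|\nabla u|^2+\int_\Sigma|\pa_\nu u|^2.
\]

\begin{proposition}\label{p:virial}
For $h\le h_0$ we have $|J_h|\le C$, the derivative $J_h'$ is locally Lipschitz, and for a.e. $t$,
\begin{equation}\label{e:main}
J_h''+\frac h4\,\cD_h\le2E(u)+Ch^{-2}+C\int_{G_h(t)}|u|^q.
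\end{equation}
\end{proposition}

\begin{proof}
We derive two upper bounds for $J_h''$ and average them.

Using the minimizer at one time as a competitor at a nearby time, and conversely, we find $J_h'=\la\Psi-Y,\dot\Psi\ra$. This is locally Lipschitz, and a.e.
\[
J_h''=\|\dot\Psi\|^2-\la\dot Y,\dot\Psi\ra+\la\xi\circ\Psi,\ddot\Psi\ra.
\]
By \eqref{e:coco}, $\la\dot Y,\dot\Psi\ra\ge\frac12\|\dot Y\|^2$. We also have $\ddot\Psi=(\pa_tv+v\cdot\nabla v)\circ\Psi$ and
\[
\sigma(\pa_tv+v\cdot\nabla v)=\pa_tj_h+\dive(\sigma v\otimes v).
\]
An integration by parts therefore gives
\[
J_h''\le\int\xi\cdot\pa_tj_h+\int\nabla T:\sigma v\otimes v-\frac12\|\dot Y\|^2.
\]
By the Cauchy--Schwarz inequality, $|z\cdot j_h|^2\le\sigma\,(\eta_h*|z\cdot\nabla u|^2)$ for every $z\in\R^n$. In other words, $\sigma v\otimes v\le\eta_h*\cS$. Since $\nabla T\ge0$, we obtain the first bound,
\begin{equation}\label{e:first}
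J_h''\le\int\xi\cdot\pa_tj_h+\int\Pi:\cS-\frac12\|\dot Y\|^2.
\end{equation}

For the second bound, freeze $T$ and $\phi$ at time $t$, and use $T\circ\Psi(s)$ as a competitor at time $s$. With $\omega=\sigma(s)-\sigma(t)$ this gives
\[
J_h(s)\le J_h(t)+\int\phi\,\omega+\frac\lambda2\iint W(T(x)-T(x'))\,\omega(x)\omega(x').
\]
The last term is nonpositive by (W3). So $J_h(s)-\int\phi\,\sigma(s)$ has a maximum at $s=t$. At a point where $J_h''$ exists, it follows that
\begin{equation}\label{e:second}
J_h''\le\int\phi\,\pa_t^2\sigma=\int\xi\cdot\pa_tj_h.
\end{equation}

The quantity $\int\xi\cdot\pa_tj_h$ is the right side of \eqref{e:virial} for the frozen field $X$. Since $n(p-1)=4$,
\[
\int|\nabla u|^2-\frac{n(p-1)}{p+1}\int|u|^q=2E(u)-2\int V\rho.
\]
Hence parts (a) and (b) of Lemma \ref{l:X} give
\[
\int\xi\cdot\pa_tj_h\le2E(u)-\int\Pi:\cS-\frac L2\int_\Sigma|\pa_\nu u|^2+Ch^{-2}+C\int_{G_h(t)}|u|^q.
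\]
Insert this in the average of \eqref{e:first} and \eqref{e:second}. By parts (a) and (c), $\int\Pi:\cS\ge\frac12\int_{N_h(t)}|\nabla u|^2$. Since $h\le\min(1,L)$, this proves \eqref{e:main}.
\end{proof}

\section{Blowup for the mass-critical NLS \eqref{e:nls}}\label{s:crit}

\subsection{A local estimate at small mass}
For an interval $I'\subset I$ write $\cB(I')=\int_{I'}\int_\Sigma|\pa_\nu u|^2$. The next lemma does not use Section \ref{s:cluster}.

\begin{lemma}\label{l:local}
There is $\veps=\veps(n)>0$ with the following property. Let $B(r)$ and $B(r+d)$ be concentric embedded balls in $\T$ with $r+d\le1$, and let $S=B(r+d)\setminus B(r)$. Let $I'\subset I$ be compact with $|I'|\le1$. Suppose that $\rho_t(B(r+d))\le2\veps$ for all $t\in I'$. Then
\begin{equation}\label{e:local}
\int_{I'}\int_{B(r)}|u|^q\le C\Big(d^{-2}+d^{-1}\int_{I'}\|\nabla u\|_{L^2(S)}\,dt+|I'|^{1/5}\cB(I')^{4/5}\Big).
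\end{equation}
\end{lemma}

\begin{proof}
Denote the bracket in \eqref{e:local} by $\mathcal R$; note that $\mathcal R\ge1$. Lift the balls to $\R^n$ with center in a fixed fundamental cell. Put
\[
r_k=r+d(1-2^{-k}),\qquad a_k=\int_{I'}\int_{B(r_k)}|u|^q.
\]
The sequence $a_k$ is bounded. Let $\chi_k$ be a standard cutoff, equal to $1$ on $B(r_k)$ and supported in $B(r_{k+1})$. By \eqref{e:ext}, the function $w=\chi_ku$ solves
\[
iw_t+\frac12\Delta w=-\chi_k|u|^{q-2}u+f_k-\frac12\chi_k\pa_\nu u\,dS\qquad\text{on }\R^n.
\]
Here $f_k=\nabla\chi_k\cdot\nabla u+(\frac12\Delta\chi_k+V\chi_k)u$, so that $\|f_k\|_{L^1(I',L^2)}\le C4^k\mathcal R$. For any subinterval $I''$ of $I'$, \eqref{e:str} and Lemma \ref{l:source} give
\begin{align*}
\|u\|_{L^q(I''\times B(r_k))}\le C_n\Big(\sqrt{2\veps}&+\|u\|^{q-1}_{L^q(I''\times B(r_{k+1}))}\\
&+\|f_k\|_{L^1(I'',L^2)}+C|I''|^{1/8}\cB(I'')^{1/2}\Big).
\end{align*}

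Divide $I'$ from left to right, ending each subinterval as soon as one of the last three terms in the bracket reaches $\sqrt\veps$. The first of these terms ends at most $\veps^{-q'/2}a_{k+1}$ subintervals. The second ends at most $C4^k\mathcal R$. When the third ends a subinterval, $|I''|^{1/5}\cB(I'')^{4/5}$ equals a fixed positive constant. By H\"older's inequality this happens at most $C\mathcal R$ times.

Each subinterval contributes at most $(5C_n)^q\veps^{q/2}$ to $a_k$. Therefore
\[
a_k\le(5C_n)^q\veps^{(q-q')/2}\,a_{k+1}+C4^k\mathcal R.
\]
Since $q>q'$, we can fix $\veps(n)$ so that the coefficient of $a_{k+1}$ is at most $\frac18$. Iterating gives $a_0\le C\mathcal R$.
\end{proof}

\subsection{The forcing term}
Lemma \ref{l:local} needs the gradient only on a thin shell. We choose this shell inside $N_h(t)$. Define $\Theta>1$, independent of $h$, by $\Theta h=10\lceil1/\kappa\rceil d$.

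\begin{lemma}\label{l:forcing}
Let $H=\Theta h\le h_0$, and let $I_1\subset I$ be compact with $|I_1|\le1$. Put $\Lambda=\int_{I_1}\cD_h\,dt$. Then
\[
\int_{I_1}\int_{G_H(t)}|u|^q\le Ch^{-n-3}\Big(1+|I_1|^{1/2}\Lambda^{1/2}+|I_1|^{1/5}\Lambda^{4/5}\Big).
\]
\end{lemma}

\begin{proof}
All objects from Section \ref{s:cluster} are taken at resolution $h$, except for $G_H$. Divide $I_1$ into at most $1+Ch^{-1}|I_1|^{1/2}\Lambda^{1/2}$ intervals $I'$ with $\int_{I'}\|\dot Y\|\,dt\le L\sqrt{\kappa\veps}$. Cover $\T$ by at most $Ch^{-n}$ balls of radius $H/4$.

Fix one interval $I'$ and one ball $B(x_0,H/4)$. We may assume that the ball meets $G_H(s)$ for some $s\in I'$, since otherwise this pair contributes nothing. Then $\rho_s(B(x_0,3H/4))<\veps$. The annulus $H/4\le|x-x_0|<3H/4$ consists of $\lceil1/\kappa\rceil$ shells of width $5d$. One of them, say $r\le|x-x_0|<r+5d$, has mass at most $\kappa\veps$ at time $s$. Let
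\[
S=\{r+2d\le|x-x_0|<r+3d\}.
\]
By Lemma \ref{l:X}(d), for all $t\in I'$ and $x\in S$,
\[
\rho_t(B(x,d))\le\rho_s(B(x,2d))+2\kappa\veps\le3\kappa\veps,\qquad\rho_t(B(x_0,r+3d))\le2\veps.
\]
So $S\subset N_h(t)$ throughout $I'$, and Lemma \ref{l:local} applies with the radii $r+2d$ and $r+3d$. It yields
\[
\int_{I'}\int_{B(x_0,H/4)}|u|^q\le C\Big(h^{-2}+h^{-1}\int_{I'}\cD_h^{1/2}\,dt+|I'|^{1/5}\cB(I')^{4/5}\Big).
\]
Sum over the balls and the intervals, and use H\"older's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{t:crit}}
Let $E=E(u)<0$, and take any $\tau>0$ with $4\tau<\min(1,|I|)$. After a translation in time, $[-2\tau,2\tau]\subset I$. For $k\ge0$ set
\[
h_k=\Theta^{-k}h_0,\qquad I_k=\{|t|\le(2-2^{-k})\tau\},
\]
\[
y_k=1+\tau\int_{I_{k+1}}\int_{G_{h_k}(t)}|u|^q,\qquad\Lambda_k=\int_{I_k}\cD_{h_k}\,dt.
\]
The sequence $y_k$ is bounded, because $u\in C([-2\tau,2\tau],L^q)$.

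Choose a smooth $\theta_k$ with $0\le\theta_k\le1$, equal to $1$ on $I_k$ and supported in $I_{k+1}$, such that $\int|\theta_k''|\le C2^k/\tau$. Multiply \eqref{e:main}, with $h=h_k$, by $\tau\theta_k$ and integrate. Since $|J_{h_k}|\le C$, we have $\tau|\int\theta_kJ_{h_k}''|\le C2^k$. It follows that
\begin{equation}\label{e:it1}
\tau^2|E|+\tau\Lambda_k\le C^{k+1}y_k.
\end{equation}
Next apply Lemma \ref{l:forcing} on $I_{k+1}$, with $H=h_k$ and $h=h_{k+1}$. As $\tau\le1$, it gives
\begin{equation}\label{e:it2}
y_k\le C^{k+1}(1+\tau\Lambda_{k+1})^{4/5}.
\end{equation}
Together, \eqref{e:it1} and \eqref{e:it2} show that $y_k\le C^{k+1}y_{k+1}^{4/5}$. Since $y_k$ is bounded,
\[
\log y_0\le\log C\,\sum_{k\ge0}(k+1)(4/5)^k=25\log C.
\]
Now \eqref{e:it1} with $k=0$ gives $\tau^2|E|\le C$, with $C$ depending only on $M$, $D$ and $V$. Hence
\[
\min(1,|I|)^2\,|E|\le16C=:E_*.
\]
If $E<-E_*$, this forces $|I|\le(E_*/|E|)^{1/2}$. \qed

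\begin{proof}[Proof of Corollary \ref{c:2d}]
Approximate $u_0$ in $H_0^1$ by data in $H^2\cap H^1_0$ of the same mass. Eventually they satisfy \eqref{e:hyp}. By Proposition \ref{p:lwp}, their solutions eventually exist on any given compact subinterval of the lifespan of $u$. By Theorem \ref{t:crit}, this subinterval has length at most $(E_*/|E(u_0)|)^{1/2}$. So the lifespan is bounded, and the gradient diverges at both ends by Proposition \ref{p:lwp}.
\end{proof}

\begin{remark}\label{r:rot}
Suppose that $D\subset\R^n$ and $V$ are invariant under rotations of the $(x_1,x_2)$-plane, as for an annulus or a solid torus. Add the rotation term $-\Omega L_zu$ of \cite{BHHZ} to \eqref{e:nls}. A passage to the rotating frame removes it. So Theorem \ref{t:crit} holds for every $\Omega$, with $E$ equal to the total energy minus the angular momentum term. This is the quantity that appears in \cite[Lemma 4.1]{BHHZ}.
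\end{remark}

\section{Blowup for the mass-supercritical NLS with rotation}\label{s:super}

\subsection{The multiplier of Liu and Yang}
Let $m\ge0$ be a nonzero, compactly supported function on $\R$ with $\sqrt m\in H^1$. Put $F(s)=\int_{-\infty}^sm$ and
\[
m_\triangle(s)=\sup_{r>0,\ \pm}\ \frac2{r^2}\int_0^r(r-z)\,m(s\pm z)\,dz\ \ge m(s).
\]
For $\theta>0$ let $g_\theta$ be the $L^2$ projection of $F/\theta$ onto the closed convex set $\{\psi\in F/\theta+L^2(\R):\psi'\le1\}$. We quote \cite[Lemmas 2.1 and 2.2]{LY}.

\begin{lemma}\label{l:LY}
The function $g_\theta$ is Lipschitz, and $0\le g_\theta\le\|m\|_1/\theta$. Almost everywhere, $g_\theta'=1$ on $\{m_\triangle>\theta\}$ and $g_\theta'=m/\theta$ on $\{m_\triangle\le\theta\}$. Moreover $m_\triangle\in H^1_{loc}$, and
\[
\int\frac{|m_\triangle'|^2}{m_\triangle}\le C\int|(\sqrt m)'|^2
\]
with an absolute constant $C$.
\end{lemma}

Following \cite{Ya,LY}, take $\theta_0>0$, $\Lambda>1$ and $\theta_1=e^\Lambda\theta_0$, and average:
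\[
G=\frac1\Lambda\int_{\theta_0}^{\theta_1}g_\theta\,\frac{d\theta}\theta.
\]
With $\zeta=\min(\theta_1,\max(m_\triangle,\theta_0))$ we have $\Lambda G'=\log(\zeta/\theta_0)+m(\zeta^{-1}-\theta_1^{-1})$. Hence $\Lambda|G''|\le(|m'|+|m_\triangle'|)/m_\triangle$. It follows that
\begin{gather}
0\le G\le\|m\|_1/\theta_0,\qquad0\le G'\le1,\qquad G'=1\ \text{ on }\{m\ge\theta_1\},\label{e:G1}\\
\int|G''|^2m\le C\Lambda^{-2}\int|(\sqrt m)'|^2.\label{e:G2}
\end{gather}
Two densities $m,\tilde m$ of equal mass lead to the same convex sets. The variational inequality for projections and Jensen's inequality then give
\begin{equation}\label{e:G3}
\int(G-\tilde G)(F-\tilde F)\ge\theta_0\int|G-\tilde G|^2.
\end{equation}

\subsection{Proof of Theorem \ref{t:super}}
Write $\alpha=p-1$, $\beta=(n-1)\alpha/4\le1$, $K=\|\nabla_Au\|_2^2$ and $P=\int|u|^{p+1}$. Since $n\alpha>4$, we can fix $\delta>0$ with
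\[
c_1:=(1-2\delta)\,n\alpha/4\ge1+4\delta.
\]
Regard $D$ as an open subset of a closed Riemannian manifold, and extend $u$ by zero. Take a finite atlas in which the metric is nearly Euclidean, and a subordinate partition of unity made of squares of smooth functions. Let $f_a$ run through the coordinate functions of all charts, and let $\chi_a\ge0$ be the cutoff of the chart of $f_a$. We can arrange that
\begin{equation}\label{e:frame}
(1-\delta)g\le\sum_a\chi_a^2\,df_a\otimes df_a\le(1+\delta)g.
\end{equation}
Let $\ell\in(0,1)$ be small and $\Lambda$ large, and put $\theta_0=2M/\ell$. Below, $C$ does not depend on $\ell$, $\Lambda$ or $u$, while $C'$ may depend on $\ell$ and $\Lambda$.

\smallskip\noindent\textbf{Step 1. The multiplier.}
In the chart of $f_a$ write $x=(s,y)$ with $s=f_a$, and let $w_a=\chi_a|u|(\det g)^{1/4}$. The diamagnetic inequality gives $\|\nabla w_a\|_2^2\le C(K+M)$. Fix $\omega_a\in C_c^\infty(\R)$ with $\int\omega_a^2=1$, supported away from $f_a(\operatorname{supp}\chi_a)$. Set
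\[
m_a(t,s)=\int w_a^2\,dy+\Big(2M-\int\chi_a^2\rho\Big)\omega_a(s)^2.
\]
This density has the constant mass $2M$, and $\int|\pa_s\sqrt{m_a}|^2\le C(K+M)$. Let $F_a$ and $G_a$ be the associated functions, so that $0\le G_a\le\ell$. Fix a smooth vector field $N$ equal to $\nu$ on $\Sigma$, and define
\[
X=\sum_a\chi_a^2\,G_a(t,f_a)\nabla f_a+C_2\,\ell N,\qquad\mathcal V(t)=\int X\cdot j.
\]
We choose $C_2$ so that $X\cdot\nu\ge0$ on $\Sigma$. Then $|X|\le C\ell$, $|\mathcal V|\le C\sqrt{MK}$, and
\begin{equation}\label{e:DX}
\nabla X=\sum_a\chi_a^2\,G_a'(t,f_a)\,df_a\otimes df_a+O(\ell).
\end{equation}

\smallskip\noindent\textbf{Step 2. The time dependence of $X$.}
Let $\pi_a(t,s)$ be the density of the image of $\chi_a^2\,\nabla f_a\cdot j\,d\mathrm{vol}$ under $f_a$. Since $H^1(\R^n)\subset L^\infty_sL^2_y$, we have $\pi_a\in C(I,L^2(\R))$. The continuity equation gives $\pa_tF_a=-\pi_a+R_a$, where
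\[
R_a(t,s)=\int_{\{f_a<s\}}j\cdot\nabla\chi_a^2-\Big(\int j\cdot\nabla\chi_a^2\Big)\int_{-\infty}^s\omega_a^2.
\]
The function $R_a$ is supported in a fixed interval, and $|R_a|\le C\sqrt{MK}$. By \eqref{e:G3}, $G_a$ is locally Lipschitz in $t$ for the $L^2$ distance. Moreover, for a.e. $t$,
\[
\int\pa_tG_a\,\pi_a\le-\theta_0\|\pa_tG_a\|_2^2+\|\pa_tG_a\|_2\|R_a\|_2\le\frac{\|R_a\|_2^2}{4\theta_0}\le C\ell K.
\]
Now
\[
\mathcal V(t')-\mathcal V(t)=\int X(t)\cdot\big(j(t')-j(t)\big)+\sum_a\int\big(G_a(t')-G_a(t)\big)\pi_a(t').
\]
So $\mathcal V$ is locally Lipschitz. For a.e. $t$, its derivative is at most $C\ell K$ plus the right side of \eqref{e:virial} for the frozen field $X(t)$.

\smallskip\noindent\textbf{Step 3. The terms of \eqref{e:virial}.}
The boundary term is nonpositive. The terms with $dA$ and $\nabla V$ are at most $C(M+\sqrt{MK})$. By \eqref{e:frame} and \eqref{e:DX},
\[
\int\nabla X:\cS\le(1+\delta+C\ell)K.
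\]
Next, $|\nabla\dive X|\le C+C\sum_a\chi_a^2|G_a''(t,f_a)|$ and $|\nabla\rho|\le2|u||\nabla_Au|$. We integrate by parts once, which is justified by mollifying $G_a\in H^2_{loc}(\R)$. Then \eqref{e:G2} gives
\[
\Big|\int\dive X\,\Delta\rho\Big|\le C\sqrt{MK}+C\Lambda^{-1}(K+M).
\]
For the nonlinear term we use \eqref{e:G1} and the bound $\chi_a^2\le\ell+C'\chi_a^{p+1}$. They give
\[
\int\dive X\,|u|^{p+1}\ge\big(n(1-\delta)-C\ell\big)P-C'\sum_a\int_{\{m_a<\theta_1\}}\int w_a^{p+1}\,dy\,ds.
\]
The Gagliardo--Nirenberg inequality in $\R^{n-1}$ bounds the inner integral by $Cm_a^{1+\alpha/2-\beta}\|\nabla_yw_a\|_{L^2_y}^{2\beta}$. By H\"older's inequality, each term of the last sum is then at most $C\theta_1^{\alpha/2}M^{1-\beta}(K+M)^\beta$. Recall that $\theta_1\le C'M$.

\smallskip\noindent\textbf{Step 4. Conclusion.}
Fix $\ell$ small and $\Lambda$ large. Steps 2 and 3 yield
\[
\mathcal V'\le(1+2\delta)K-\frac{4c_1}{p+1}P+C'M+C'M^{1+\alpha/2-\beta}(K+M)^\beta.
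\]
Here $\frac4{p+1}P=K-2E+O(M)$. If $\beta<1$, Young's inequality bounds the last term by $\delta(K+M)+C'M^\gamma$. If $\beta=1$ and $M\le M_*$ with $M_*$ small, that term is at most $\delta(K+M)$. Therefore
\begin{equation}\label{e:ric}
\mathcal V'\le-\delta K+2c_1E+C'(M+M^\gamma),
\end{equation}
where $M^\gamma$ is omitted if $\beta=1$. Under (a) or (b), with $C_*$ large, we get $\mathcal V'\le-c\,\mathcal V^2/M-|E|$. So $\arctan\big(\mathcal V\sqrt{c/(M|E|)}\big)$ decreases at a rate of at least $\sqrt{c|E|/M}$. Hence $|I|\le\pi\sqrt{M/(c|E|)}$. \qed

\begin{remark}
Let $D\subset\R^n$ be a smooth bounded domain, let $V\ge0$, and let $u\ne0$ have $E\le0$. The diamagnetic and Gagliardo--Nirenberg inequalities give $(K/M)^{n\alpha/4-1}\ge cM^{-\alpha/2}$. For small $M$, \eqref{e:ric} then becomes $\mathcal V'\le-\delta K/2$, and $I$ is again bounded. So, for the powers in Theorem \ref{t:super} and at small mass, the condition $E\le0$ suffices on every such domain.
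\end{remark}

\section{Standing waves with negative energy}\label{s:standing}

\begin{proposition}\label{p:sharp}
Let $V=0$ and $1+\frac4n\le p<1+\frac4{n-1}$. Let $D=\R^n/\Z^n$, or let $n=2$ and $D=\{1<|x|<2\}$. For every large $M$, equation \eqref{e:nls} has a standing wave of mass $M$ and energy at most $-cM^\gamma$.
\end{proposition}

\begin{proof}
Minimize $E$ at mass $M$ among the functions in $H^1_0(D)$ that are independent of $x_n$ (on the torus) or radial (on the annulus). These functions depend on $n-1$ variables $y$. With $\alpha$ and $\beta<1$ as in Section \ref{s:super}, they satisfy
\[
\int|u|^{p+1}\le CM^{1+\alpha/2-\beta}\|u\|_{H^1}^{2\beta}.
\]
So minimizing sequences are bounded in $H^1$, and Rellich's theorem gives a minimizer. It solves the stationary equation and lies in $H^2$ by elliptic regularity. Hence it generates a standing wave.

To bound its energy, take a fixed bump in the variables $y$, contract it by a factor $k\ge1$, and normalize its mass to $M$. The resulting energy is at most $CMk^2-cM^{1+\alpha/2}k^{2\beta}$. For $k^2=c'M^{\gamma-1}$, with $c'$ small and $M$ large, this is at most $-cM^\gamma$.
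\end{proof}

At $p=1+4/n$ we have $\gamma=3$. So on these two containers the level in Theorem \ref{t:crit} satisfies $E_*(M)\ge cM^3$ for large $M$.

\section{Concluding remarks}
We end with the limits of the results.

1. The proof of Theorem \ref{t:crit} does not give the best value of $E_*$. Proposition \ref{p:sharp} and Theorem \ref{t:super} suggest that $E_*(M)\le C(1+M^3)$. We have not proved this.

2. At the mass-critical power we use that $\nabla X=\Id$ holds exactly on the clusters. Curvature destroys this identity, and a magnetic field adds the angular momentum of each cluster to the forcing. So Theorem \ref{t:crit} does not cover curved manifolds, nor rotation beyond the symmetric case of Remark \ref{r:rot}.

3. Theorem \ref{t:super} does not cover large mass at $p=1+4/(n-1)$, nor larger powers. In these cases a bounded amount of mass can concentrate along a closed curve. No small field $X$ satisfies $\nabla X=\Id$ along such a curve, so one would need a multiplier that acts only in the normal directions.

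\end{document}
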